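# Optimal boundary regularity for Monge–Ampère equations with degenerate densities on arbitrary convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem $\det D^2u=f/g(\nabla u)$, $\nabla u(X)=Y$, where $X,Y\subset\mathbb R^n$ are arbitrary bounded convex domains and $f,g$ vanish like the powers $\alpha,\beta\ge0$ of the distance to the boundary. The right hand side may tend to $0$ or to $\infty$. If $\gamma=\frac{1+\alpha}{1+\beta}\ge\frac13$, we prove that $u\in C^{1,\kappa}(\overline X)$ for all $\kappa<\min\{1,\gamma\}$, together with the optimal global $W^{2,p}$ estimates. The main tool is a new monotonicity formula for the shape of sections.

## 1. Introduction

Let $X,Y\subset\mathbb R^n$ be bounded open convex sets, and let $d_X,d_Y$ be the distances to their boundaries. We study the second boundary value problem
$$\det D^2u=\frac{f}{g(\nabla u)}\ \text{ in }X,\qquad \nabla u(X)=Y,\qquad f=a\,d_X^{\alpha},\quad g=b\,d_Y^{\beta}.\tag{1.1}$$
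Here $\alpha,\beta\ge0$, the functions $a\in C(\overline X)$ and $b\in C(\overline Y)$ are positive, and $\int f=\int g$. The solution is Brenier's convex potential [Br], so that $T=\nabla u$ is the optimal transport from $\mu=f\,dx$ to $\nu=g\,dy$. Put
$$\gamma:=\frac{1+\alpha}{1+\beta}.$$
Between half spaces the model solution is
$$U(x)=\frac{|x'|^2}{2}+\frac{x_n^{1+\gamma}}{1+\gamma},\qquad \det D^2U=\gamma\,x_n^{\gamma-1}.$$
Its right hand side vanishes on the boundary if $\alpha>\beta$ and is unbounded if $\alpha<\beta$.

For the Dirichlet problem, the shape of boundary sections was determined by Savin when the right hand side is nondegenerate [S1] or vanishes like a power of the distance [S2]. Savin and Zhang [SZ] treated the unbounded case. These localization theorems assume that the boundary data separate quadratically from their tangent planes.

For (1.1) with $\alpha=\beta=0$, Caffarelli [C2] proved a global $C^{1,\sigma}$ estimate with small $\sigma$. Global $C^{2,\sigma}$ estimates in regular domains are due to Delanoë [D], Caffarelli [C3], Urbas [U] and Chen–Liu–Wang [CLW]. In arbitrary convex domains the optimal regularity is $C^{1,1-\varepsilon}\cap W^{2,p}$. This was proved by Savin–Yu [SY] in the plane for constant densities, and by Collins–Tong [CT] in all dimensions for positive Dini continuous densities. See also [CFT, W] for the nondegenerate problem.

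The degenerate problem was taken up by Jhaveri and Savin [JS]. They proved a global $C^{1,\sigma}$ estimate with small $\sigma$, and the optimal regularity in planar $C^{1,1}$ uniformly convex domains. Homogeneous densities on cones are studied in [CT, LLMZ]. To our knowledge, for $\alpha+\beta>0$ the small exponent of [JS] is the best available in general convex domains, even in the plane.

Our results require neither smoothness nor strict convexity of the domains.

**Theorem 1.1.** *Let $u$ solve (1.1), and assume $\gamma\ge\frac13$, that is, $\beta\le3\alpha+2$. Then $u\in C^{1,\kappa}(\overline X)$ for every $\kappa<\min\{1,\gamma\}$.*

**Theorem 1.2.** *Under the same assumptions, $u\in W^{2,p}(X)$ for every $p<\infty$ if $\gamma\ge1$, and for every $p<\frac1{1-\gamma}$ if $\gamma<1$.*

In particular, if $\alpha=\beta$, then $T$ and $T^{-1}$ belong to $C^{1-\varepsilon}\cap W^{1,p}$ up to the boundary, whatever the order of vanishing. Applying Theorem 1.1 to $u$ and to its Legendre transform, we obtain a localization theorem for the sections
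$$S_h(x_0)=\{x\in\overline X:\ u(x)<u(x_0)+Tx_0\cdot(x-x_0)+h\}.$$

**Corollary 1.3.** *If $\frac13\le\gamma\le1$ and $\varepsilon>0$, then for all $x_0\in\overline X$ and all small $h$,*
$$\overline X\cap B_{h^{1/(1+\gamma)+\varepsilon}}(x_0)\subset S_h(x_0)\subset B_{h^{1/2-\varepsilon}}(x_0).$$

The exponents are optimal. If $X=Y=B_1$ and $a,b$ are constant, then $T$ is radial and $1-|Tx|\approx(1-|x|)^\gamma$. For $\gamma<1$ this excludes both $\kappa>\gamma$ and $p=\frac1{1-\gamma}$. Also, $u$ need not be $C^{1,1}$ even when $\alpha=\beta=0$ (see [CT]).

We do not reach the optimal exponent when $\gamma<\frac13$. For $3\alpha+2<\beta<8\alpha+8$ the proof still gives an exponent independent of the dimension, namely every $\kappa<\frac{1-s_1}{1+s_1}$, where $s_1>0$ solves $(2+\alpha)s_1^2+\alpha s_1=\beta/4$.

The monotonicity formula of [CT] is an equality only on homogeneous solutions. For $\alpha\ne\beta$ the function $U$ is not homogeneous, so that formula is not sharp on it. We prove a different formula, which also records the eccentricity of the sections and is sharp on $U$. It comes from moving one section onto another along geodesics of the metric $D^2u$. We use Kolesnikov's computation of the curvature of this metric [K], and the observation of Klartag and Kolesnikov [KK] that the curvature controls $\nabla\log u_{ee}$. Directions in which $X$ looks flat are handled by a Pogorelov type estimate, following the strategy of [C3, CLW, JS].

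In Section 2 we state these two estimates. In Section 3 we study sections and deduce Theorem 1.1. Sections 4 and 5 prove the monotonicity formula, Section 6 treats the flat directions, and Section 7 proves Theorem 1.2.

## 2. Statement of main results

Constants are *universal* if they depend only on $n,\alpha,\beta$, $\sup a/\inf a$ and $\sup b/\inf b$. Unless stated otherwise, $c,C$ are universal, and $A\approx B$ means $cB\le A\le CB$.

We take $u$ on $\overline X$ and $v$ on $\overline Y$ to be conjugate to each other, and set
$$G(x,y):=u(x)+v(y)-x\cdot y\ge0.$$
By [JS], or Lemma 3.1 below, $T$ extends to a homeomorphism of $\overline X$ onto $\overline Y$. Fix a base point $x_0\in\overline X$, let $y_0=Tx_0$, and write
$$S_h=\{x\in\overline X:G(x,y_0)<h\},\qquad S_h^*=\{y\in\overline Y:G(x_0,y)<h\}.$$
When convenient we normalize $x_0=y_0=0$ and $u(0)=v(0)=0$. Define
$$V(h)=\mu(S_h),\qquad \delta_X(h)=\sup_{S_h}d_X,\qquad \delta_Y(h)=\sup_{S_h^*}d_Y.$$

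There are two natural norms on vectors $e\in\mathbb R^n$. The first has unit ball $S_h-S_h$. The second is
$$|e|_h:=\sup_{y,y'\in S_h^*}e\cdot(y-y').$$
By John's lemma their squares are comparable to quadratic forms. In a suitable basis these forms are $\sum p_ie_i^2$ and $\sum q_ie_i^2$, and we let
$$Q_h(e):=\sum\sqrt{p_iq_i}\,e_i^2$$
be their geometric mean. The geometric mean is monotone in each argument [Bh, Chapter 4], so $Q_h$ is well defined up to dimensional constants. It plays the role of $D^2u$ at height $h$.

For $e\ne0$ and $s,t\in[0,1]$, set
$$\Phi(h):=V(h)\,\delta_X(h)^{\alpha s}\,\delta_Y(h)^{-\beta t}\,Q_h(e)^{-s}\,h^{-\omega},\qquad
\omega:=\frac n2+\frac{s^2}2+\frac{\alpha(1+s)^2}4+\frac{\beta(1-t)^2}4.$$
The next two theorems hold for all $\alpha,\beta\ge0$.

**Theorem 2.1 (monotonicity).** *There is a universal $c_0>0$ with the following property. For each $\lambda\in(0,\frac14]$ there is $h_0>0$, independent of $x_0,e,s,t$, such that*
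$$\Phi(\lambda h)\ge c_0\,\Phi(h)\qquad\text{for all }h\le h_0.$$

The point is that $c_0$ does not depend on $\lambda$. For the model $U$ with $\gamma\le1$, $e=e_n$ and $s=t=\frac{1-\gamma}{1+\gamma}$, the function $\Phi$ is comparable to a constant.

We say that $e$ is *$R$-flat at height $h$* if there is $x\in S_h$ such that both points $x\pm Rh\,e/|e|_h$ lie in $\overline X$.

**Theorem 2.2 (flat directions).** *There is a universal $C_0$ with the following property. For each $\lambda\in(0,1)$ there are $R,h_0>0$, independent of $x_0$, such that if $h\le h_0$ and $e$ is $R$-flat at height $h$, then*
$$|e|_{\lambda h}\le C_0\lambda^{1/2}|e|_h.$$

## 3. Geometry of sections and proof of Theorem 1.1

We will also need approximations and limits of (1.1). A *system* consists of open convex sets $X,Y$, possibly unbounded, nonzero locally finite absolutely continuous measures $\mu,\nu$ on them, and continuous convex functions $u,v$ on $\overline X,\overline Y$ with $G\ge0$, such that:

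- **(H1)** some measure on $\Gamma:=\{G=0\}$ has marginals $\mu$ and $\nu$;
- **(H2)** each of the functions $G(x,\cdot)$ and $G(\cdot,y)$ has compact sublevel sets and minimum $0$;
- **(H3)** $\mu(x+\tau(E-x))\ge c\,\tau^N\mu(E)$ for $x\in\overline X$, $E\subset\overline X$ and $0<\tau\le1$, and likewise for $\nu$.

Since $d_X$ and $d_Y$ are concave, (1.1) defines a system with $N=n+\alpha+\beta+1$.

The next lemma is a form of the engulfing property of [C2, JS]. Its proof uses a packing argument in the spirit of [JS].

**Lemma 3.1.** *In any system,*
$$G(x,q')\le C\big[G(x,q)+G(p,q)+G(p,q')\big]\qquad\text{for all }x,p\in\overline X,\ q,q'\in\overline Y.\tag{3.1}$$
*The set $\Gamma$ is the graph of a homeomorphism $T:\overline X\to\overline Y$, and $T(X)=Y$. With the base point normalized to the origin, we have*
$$T(S_h)\subset S^*_{Ch},\qquad \nu(S_h^*)\approx V(h)\approx V(2h),\qquad |x\cdot y|\le Ch\ \text{ on }S_h\times S_h^*,\tag{3.2}$$
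$$\tau^{1/\sigma}u(x)\le u(\tau x)\le\tau^{1+\sigma}u(x)\qquad(0\le\tau\le1),\tag{3.3}$$
*for a universal $\sigma>0$. The same statements hold with $X$ and $Y$ exchanged.*

*Proof.* Let $A(q,h)=\{G(\cdot,q)<h\}$ and $B(p,h)=\{G(p,\cdot)<h\}$. Contracting toward a zero of $G$ and using (H3), we see that doubling $h$ changes the measures of these sets by a bounded factor.

Suppose $G(p,q)<h$. If $x\in A(q,h)$, $m=\frac{x+p}2$ and $(m,y)\in\Gamma$, then
$$G(p,y)+G(x,y)=u(p)+u(x)-2u(m)\le G(p,q)+G(x,q)<2h.$$
By (H1) and (H3), $\mu(A(q,h))\le C\nu(B(p,2h))$. By symmetry,
$$\mu(A(q,h))\approx\nu(B(p,h)).\tag{3.4}$$

Now let $h$ exceed the three terms on the right of (3.1). Put $q''=\frac{q+q'}2\in B(p,h)$ and $A''=A(q'',h)$. The difference $G(\cdot,q)+G(\cdot,q')-2G(\cdot,q'')$ is constant, and evaluation at $p$ shows that it is less than $2h$. Hence
$$A''\subset A(q,4h)\cap A(q',4h),$$
and the affine function $\ell=G(\cdot,q')-G(\cdot,q)$ satisfies $|\ell|\le4h$ on $A''$. By (3.4), $\mu(A(q,4h))\le C\mu(A'')$.

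Let $z$ run over a segment joining $x$ to a point of $A''$. The sets $\frac12(A''+z)$ lie in $A(q,4h)$ and have measure at least $c\mu(A'')$. Two of them are disjoint if the values $\ell(z)$ differ by more than $8h$. Thus $|\ell(x)|\le Ch$, which proves (3.1).

By (3.1), $G(x,y')\approx G(x',y)$ whenever $(x,y),(x',y')\in\Gamma$. Suppose $(0,0),(\tau x,y)\in\Gamma$ and put $\varphi(\tau)=u(\tau x)$. For almost every $\tau$ we have $\tau\varphi'=\varphi+v(y)$, and $v(y)\approx\varphi$. Integration gives (3.3).

If $(0,0),(x,0)\in\Gamma$, then (3.1) and (3.3) for $v$ give
$$\tau|x\cdot y|=|G(0,\tau y)-G(x,\tau y)|\le Cv(\tau y)\le C\tau^{1+\sigma}v(y)$$
for all $y\in Y$. Letting $\tau\to0$, we get $x=0$. So $\Gamma$ is the graph of a bijection $T$. Both $T$ and $T^{-1}$ have closed graph, and they are locally bounded by (3.1) and (H2). Hence they are continuous, and $T(X)=Y$ by invariance of domain. Finally, (3.2) follows from (3.1) and (3.4). ∎

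By (3.1), the function
$$\Delta(x,x'):=(x-x')\cdot(Tx-Tx')\approx G(x,Tx')$$
satisfies a quasi-triangle inequality. By [MS] there are a metric $\varrho$ on $\overline X$ and a universal $\varepsilon_0>0$ with $\varrho\approx\Delta^{\varepsilon_0}$.

**Lemma 3.2.** *Normalize the base point to the origin.*

(a) *If $x\in\overline X$ and $|x|_h\le Rh$, then $u(x)\le C(R)h$. The dual statement holds for $v$.*

(b) *There is a change of variables $x\mapsto Ax$, $y\mapsto A^{-T}y$ after which $S_h-S_h$ and $S_h^*-S_h^*$ are comparable to the same ellipsoid, with semiaxes $\sigma_i\le Ch^{1/2}$ along the coordinate directions, and $Q_h(e)\approx|e|^2$. In particular,*
$$|S_h||S_h^*|\le Ch^n,\qquad Q_h(e)\ge c\,|e|_h^2/h.$$

(c) *For (1.1), the diameters of $S_h$ and $S_h^*$ are at most $C'h^{\sigma/(1+\sigma)}$, with $C'$ independent of the base point.*

*Proof.* (a) If $u(x)>h$, choose $\tau<1$ with $u(\tau x)=h$. Then
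$$h\le\tau x\cdot T(\tau x)\le\tau|x|_{Ch}\le C\tau Rh.$$
So $\tau\ge c/R$, and we apply (3.3).

(b) Diagonalize the two quadratic forms of Section 2 simultaneously, and scale the coordinates so that $p_iq_i=1$. The bound on $\sigma_i$ follows from the last inequality in (3.2).

(c) By (3.3), $S_h^*$ contains a ball of radius $c'h^{1/(1+\sigma)}$. Apply (3.2), and argue symmetrically for $S_h^*$. ∎

**Theorems 2.1 and 2.2 imply Theorem 1.1.** Fix $s\in(0,1)$ with $s>\frac{\beta-\alpha}{2+\alpha+\beta}$. Let $t=\min\{s,\frac12\}$ and
$$\vartheta:=\tfrac14\big[(2+\alpha)s^2+\alpha s-\beta t(1-t)\big],\qquad
\vartheta':=\alpha(\tfrac12+s)-\beta(\tfrac12-t)+2s.$$
Both numbers are positive. Indeed, if $s\le\frac12$, then
$$4\vartheta=s\big[(2+\alpha+\beta)s-(\beta-\alpha)\big],\qquad \vartheta'=(2+\alpha+\beta)s-\tfrac12(\beta-\alpha).$$
If $s>\frac12$, then $\vartheta'>0$ and $16\vartheta>2+3\alpha-\beta\ge0$. This is the only use of $\gamma\ge\frac13$. For $\gamma<\frac13$ both numbers are positive when $s>s_1$, which gives the statement made in the introduction.

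Choose $\lambda\le\frac14$ with $\lambda^\vartheta\le c_0$ and $C_0\lambda^{1/2}\le\lambda^{(1-s)/2}$. Take $R,h_0$ from the two theorems and set $h_k=\lambda^kh_0$. In the rest of this proof, constants may depend on $s,\lambda,R,h_0$ and the data, but not on $x_0$, $k$ or the number $A$ below. Theorem 2.1 gives, for all unit vectors $e$,
$$\Phi(h_k)\ge c_0^k\,\Phi(h_0)\ge c\,h_k^{\vartheta}.\tag{3.5}$$

Let $m(h)=\operatorname{diam}S_h^*$. We claim that if $A$ is large, then
$$m(h_k)\le A\,h_k^{(1-s)/2}\qquad\text{for all }k\ge0.\tag{3.6}$$
This is clear for $k=0$. Suppose it holds for $k$ but fails for $k+1$, so that $|e|_{h_{k+1}}>Ah_{k+1}^{(1-s)/2}$ for some unit vector $e$. Write $h=h_k$. By Theorem 2.2, $e$ is not $R$-flat at height $h$. Moreover,
$$|e|_h\approx m(h)\approx Ah^{(1-s)/2}.$$

Since $e$ is not flat, no ball of radius larger than $Rh/|e|_h$ centered in $S_h$ lies in $\overline X$. Therefore
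$$\delta_X(h)\le Rh/|e|_h.\tag{3.7}$$
Also, one of the segments from $x_0$ to $x_0\pm Rhe/|e|_h$ meets $\partial X$. By Lemma 3.2(a) it does so in $S_{Ch}$. Hence $S^*_{Ch}$ meets $\partial Y$, and $\delta_Y(h)\le Cm(h)$. Together with Lemma 3.2(b), this gives
$$\delta_X\le CA^{-1}h^{(1+s)/2},\qquad \delta_Y\le CAh^{(1-s)/2},\qquad Q_h(e)\ge cA^2h^{-s},$$
$$V^2\le C\,\delta_X^\alpha\delta_Y^\beta\,|S_h||S_h^*|\le C\,\delta_X^\alpha\delta_Y^\beta\,h^n.$$
Since $t\le\frac12$, we conclude that
$$\Phi(h)\le C\,\delta_X^{\alpha(\frac12+s)}\,\delta_Y^{\beta(\frac12-t)}\,Q_h(e)^{-s}\,h^{\frac n2-\omega}\le CA^{-\vartheta'}h^{\vartheta}.$$
For large $A$ this contradicts (3.5), and (3.6) is proved.

Thus $m(h)\le Ch^{(1-s)/2}$ for all $h$ and all base points. Taking $h=2\Delta(x,x_0)\le2|x-x_0||Tx-Tx_0|$, we obtain
$$|Tx-Tx_0|\le C|x-x_0|^{\frac{1-s}{1+s}}.$$
As $s$ decreases to $\max\{0,\frac{\beta-\alpha}{2+\alpha+\beta}\}$, the exponent increases to $\min\{1,\gamma\}$. ∎

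## 4. Proof of Theorem 2.1 (I)

In this section $X,Y$ are smooth and uniformly convex, and $f=aD_X^\alpha$, $g=bD_Y^\beta$. The functions $a,b,D_X,D_Y$ are smooth and positive up to the boundary, and $D_X,D_Y$ are concave. We use $D_X,D_Y$ in place of $d_X,d_Y$ in the definition of $\Phi$. By [U], $u\in C^\infty(\overline X)$ and $D^2u>0$ on $\overline X$. Our constants will not depend on the smoothness of the data.

**Proposition 4.1.** *There is a universal $R_0$ such that, if $a$ is constant on $\mathcal O:=S_{R_0h}$ and $b$ is constant on $T(\mathcal O)$, then $\Phi(\lambda h)\ge c\,\Phi(h)$ for all $\lambda\le\frac14$.*

*Proof.* After scaling we may take $h=1$.

**Step 1: the Hessian metric.** Give $\overline X$ the metric $\mathfrak g=D^2u$, and write $y=Tx$. Then $\mu=\sqrt{f(x)g(y)}\,d\mathrm{vol}$. The Christoffel symbols are $\frac12u^{kl}u_{lij}$, so along a geodesic
$$\ddot y=-D^2u\,\ddot x.$$

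The boundary is strictly convex. To see this, let $\phi_X,\phi_Y$ be uniformly concave defining functions of $X,Y$. At a boundary point we have $D^2u\,\nabla\phi_Y=\theta\nabla\phi_X$ for some $\theta>0$. Along a geodesic through that point, the terms with $\ddot x$ and $\ddot y$ therefore cancel in
$$\big(\theta\phi_X(x)+\phi_Y(y)\big)''=\theta D^2\phi_X(\dot x,\dot x)+D^2\phi_Y(\dot y,\dot y)<0.$$
Consequently shortest paths are geodesics, and $\overline X$ can be regarded as a convex subset of a complete manifold. The Cauchy–Schwarz inequality along straight segments gives
$$\operatorname{dist}(x,x')^2\le\Delta(x,x').\tag{4.1}$$

Let $\mathrm{Ric}_\mu=\mathrm{Ric}-\mathrm{Hess}\log\sqrt{fg}$. Kolesnikov's formula [K] (see also [KK]) states that along any curve
$$\mathrm{Ric}_\mu(\dot x,\dot x)=\tfrac14\operatorname{tr}\big[(\mathfrak g^{-1}\dot{\mathfrak g})^2\big]-\tfrac12D^2\log f(\dot x,\dot x)-\tfrac12D^2\log g(\dot y,\dot y).$$
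The trace is at least $((\log u_{ee})')^2$. In $\mathcal O$, concavity of $D_X$ gives $-D^2\log f(\dot x,\dot x)\ge\alpha((\log D_X)')^2$, and similarly for $g$.

**Step 2: transport along geodesics.** Let $\rho_0\mu$ and $\rho_1\mu$ be probability measures with bounded densities, and let $r_0<r_1$. We use the following facts from [M, CMS] (see [V, Chapters 11 and 14]). There are maps $F_r$, $r_0\le r\le r_1$, injective almost everywhere, such that:

- $F_{r_0}$ is the identity, and $F_{r_1}$ pushes $\rho_0\mu$ to $\rho_1\mu$;
- for $\rho_0\mu$-almost every $x$, the curve $r\mapsto F_r(x)$ is a minimizing geodesic;
- along it, the Riemannian Jacobian $J(r)$ of $F_r$ is positive and smooth in $r$, the change of variables formula holds, and $(\log J)''\le-\frac1n((\log J)')^2-\mathrm{Ric}(\dot x,\dot x)$.

Let $\Lambda(r)$ be the logarithm of the Jacobian with respect to $\mu$, and let $\mathbb E$ denote integration against $\rho_0\mu$. Along geodesics contained in $\mathcal O$, Step 1 gives
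$$-\Lambda''\ge\frac{((\log J)')^2}{n}+\frac{((\log u_{ee})')^2}{4}+\frac\alpha2((\log D_X)')^2+\frac\beta2((\log D_Y)')^2.\tag{4.2}$$
By the change of variables formula,
$$\mathbb E\,\Lambda(r_1)=\int\rho_0\log\rho_0\,d\mu-\int\rho_1\log\rho_1\,d\mu.\tag{4.3}$$

Suppose that all speeds are at most $L$. If $\rho_0$, respectively $\rho_1$, is Lipschitz, then
$$\mathbb E\,\Lambda'(r_0)\le L\int|\nabla\rho_0|_{\mathfrak g}\,d\mu,\qquad -\mathbb E\,\Lambda'(r_1)\le L\int|\nabla\rho_1|_{\mathfrak g}\,d\mu.\tag{4.4}$$
Indeed, injectivity of $F_r$ gives
$$\int_{\{\rho_0>0\}}\big(\rho_0(F_r)e^{\Lambda(r)}-\rho_0\big)\,d\mu\le0.$$
The differential inequality for $J$ gives $e^{\Lambda(r)}\ge1-C'(r-r_0)$, with $C'$ depending on the smooth data. So we may divide by $r-r_0$ and apply Fatou's lemma. This proves the first inequality, and the second follows by reversing time.

**Step 3: measures adapted to sections.** For any base point and any $h>0$, let $\rho^h\mu$ be the probability measure with density proportional to $(h-G(\cdot,y_0))_+$. Write $\mathbb E_h$ for integration against it. By (3.2), $\rho^h\le C/V(h)$. We claim that
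$$\mathbb E_h\log\rho^h=-\log V(h)+O(1),\qquad \mathbb E_h\log u_{ee}=\log Q_h(e)+O(1),\tag{4.5}$$
$$\mathbb E_h\log D_X=\log\delta_X(h)+O(1),\qquad \mathbb E_h\log D_Y(Tx)=\log\delta_Y(h)+O(1),\tag{4.6}$$
$$\int|\nabla\rho^h|_{\mathfrak g}\,d\mu\le Ch^{-1/2}.\tag{4.7}$$

The first estimate in (4.5) follows from the bound on $\rho^h$ and Jensen's inequality.

A nonnegative concave function $D$ on a convex body $K$ satisfies $|\{D<\tau\sup_KD\}|\le n\tau|K|$. Hence $f\le CV(h)/|S_h|$ on $S_h$, and the average of $\log(\delta_X/D_X)$ over $S_h$ is bounded. The same holds for $g$ and $D_Y$ on $S^*_{Ch}\supset T(S_h)$, and $\delta_Y(Ch)\approx\delta_Y(h)$ by concavity. This gives (4.6).

Next use the coordinates of Lemma 3.2(b). The oscillation of $u_i$ on $S_h$ is at most $C\sigma_i$. The projection of $S_h$ along $e_i$ has measure at most $C|S_h|/\sigma_i$. Therefore $\int_{S_h}u_{ii}\,dx\le C|S_h|$. Arguing in the same way for $v$ on $S^*_{Ch}$, we get
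$$\frac1{V(h)}\int_{S_h}\big(\|D^2u\|+\|(D^2u)^{-1}\|\big)\,d\mu\le C.$$
This proves the second estimate in (4.5). It also proves (4.7), because on $S_h$
$$|\nabla u|^2_{\mathfrak g}=y\cdot(D^2u)^{-1}y\le Ch\,\|(D^2u)^{-1}\|.$$

**Step 4: geodesics stay in $\mathcal O$.** Let $\mathcal B_r(z)$ denote geodesic balls. By (4.1), $S_{r^2}(z)\subset\mathcal B_{C_1r}(z)$ for a universal $C_1\ge1$.

Suppose $\mathcal B_{6C_1r}(z)\subset\mathcal O$. Transport the measure $\rho^{r^2}\mu$ based at $z$ to the normalized restriction of $\mu$ to $\mathcal B_{3C_1r}(z)$, in unit time. The geodesics lie in $\mathcal O$, so $\Lambda$ is concave by (4.2), and $\Lambda(r_1)\le\Lambda'(r_0)$. By (4.3), (4.4) and (4.7),
$$\mu(\mathcal B_{3C_1r}(z))\le C\mu(S_{r^2}(z)).\tag{4.8}$$

Now suppose $\mathcal B_{10C_1r}(z)\subset\mathcal O$, and let a path of length at most $r$ join $z$ to $z'$. Choose a maximal family of disjoint sections $S_{r^2}(z_i)$ based on the path. They lie in $\mathcal B_{2C_1r}(z)$. By (4.8) at $z_i$, each of them has measure at least $c\mu(\mathcal B_{2C_1r}(z))$, so their number is bounded. By maximality, every point of the path is within $\Delta$-distance $Cr^2$ of some $z_i$. Since the path is connected,
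$$\Delta(z,z')\le Cr^2.\tag{4.9}$$

If $\mathcal O\ne\overline X$, take a shortest path from $x_0$ to $\overline X\setminus\mathcal O$, of length $r_*$. Cut it into consecutive pieces of length $c(1-c)^jr_*$, $j\ge0$, with $c$ so small that (4.9) applies to each piece. Summing in the metric $\varrho$ gives $R_0^{\varepsilon_0}\le Cr_*^{2\varepsilon_0}$. Thus, for $R_0$ large and universal, $\mathcal B_{2C_1}(x_0)\subset\mathcal O$. In particular, all minimizing geodesics between points of $S_1$ lie in $\mathcal O$.

**Step 5: conclusion.** Apply Step 2 with
$$r_0=\sqrt\lambda,\quad r_1=1,\quad \rho_0=\rho^\lambda,\quad\rho_1=\rho^1.$$
By (4.1) the speeds are bounded. Write $[\,\cdot\,]$ for the increment from $r_0$ to $r_1$. By (4.4) and (4.7),
$$\mathbb E\int_{r_0}^{r_1}-r\Lambda''\,dr=\mathbb E[\Lambda]+r_0\mathbb E\Lambda'(r_0)-r_1\mathbb E\Lambda'(r_1)\le\mathbb E[\Lambda]+C.$$

We bound the left side from below using (4.2) and the elementary inequality $r\xi^2\ge2p\xi-p^2/r$. For the four terms of (4.2) we take $p=n,\ -2s,\ 1+s,\ 1-t$, respectively. Since $\int_{r_0}^{r_1}dr/r=\frac12\log\frac1\lambda$, we obtain
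$$\mathbb E\Big(2[\log J]-s[\log u_{ee}]+\alpha(1+s)[\log D_X]+\beta(1-t)[\log D_Y]\Big)\le\mathbb E[\Lambda]+\omega\log\tfrac1\lambda+C.$$
Now $2[\log J]=2[\Lambda]-\alpha[\log D_X]-\beta[\log D_Y]$. Hence
$$\mathbb E\Big([\Lambda]+\alpha s[\log D_X]-\beta t[\log D_Y]-s[\log u_{ee}]\Big)\le\omega\log\tfrac1\lambda+C.$$
By (4.3), (4.5) and (4.6), this says that $\log\Phi(1)\le\log\Phi(\lambda)+C$. ∎

## 5. Proof of Theorem 2.1 (II)

We return to (1.1). We first freeze the coefficients near the base point and then approximate by smooth data.

Normalize the base point to the origin and scale so that the given height $h$ equals $1$. Let $R_1$ be a large universal multiple of $R_0$. Replace $a$ on $S_{R_1}$, and $b$ on $S^*_{R_1}$, by the constants that preserve the total masses. Denote the resulting system, on the same domains, by tildes. By Lemma 3.2(c), the relative change of the densities is at most $\eta$, where $\eta\to0$ as $h_0\to0$, uniformly in the base point.

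**Lemma 5.1.** *Let $\theta>0$, and let $\eta$ be small depending on $\theta$. If $\tilde y=\tilde T\tilde x$, and either $u(\tilde x)\le R_1$ or $v(\tilde y)\le R_1$, then $G(\tilde x,\tilde y)<\theta$.*

*Proof.* Choose $C$ so that $S_{CR_1}$ contains $S_{R_1}$ and $T^{-1}S^*_{R_1}$. Build a coupling of $\tilde\mu$ and $\tilde\nu$ as follows. Keep the old plan outside $S_{CR_1}$, keep the fraction $1-\eta$ of it inside, and couple the remaining masses arbitrarily. By (3.1), $G$ is bounded on the support of this last part. Since $\tilde T$ minimizes the integral of $G$ among couplings,
$$\int G(x,\tilde Tx)\,d\tilde\mu\le C\eta V(1).\tag{5.1}$$

Suppose $H:=G(\tilde x,\tilde y)\ge\theta$. Put $x^*=T^{-1}\tilde y$, $\varphi=G(\cdot,\tilde y)$ and $x_1=\frac12(\tilde x+x^*)$. By (3.3), $\varphi(x_1)\ge c_1H$. For a small universal $\varepsilon$, consider
$$z\in x^*+\varepsilon\big(S_H(x^*)-x^*\big),\qquad x=\tfrac12(\tilde x+z).$$
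Then $\varphi(z)\le\varepsilon H$. By convexity and (3.2),
$$\varphi(x)\ge\varphi(x_1)+\tfrac12(Tx_1-\tilde y)\cdot(z-x^*)\ge c_1H-C\varepsilon H.$$
Monotonicity of $\tilde T$ and the identity $z-x=x-\tilde x$ give $(z-x)\cdot(\tilde Tx-\tilde y)\ge0$. Therefore
$$0\le G(z,\tilde Tx)\le G(x,\tilde Tx)+\varphi(z)-\varphi(x).$$
So $G(x,\tilde Tx)\ge c_1\theta/2$ for all such $x$. By (H3), these points form a set of measure at least $c\mu(S_H(x^*))$.

Since $\varphi(\tilde x)=H$, (3.1) and (3.2) give $\mu(S_H(x^*))\approx\mu(S_H(\tilde x))$. One of $x^*,\tilde x$ lies in $S_{CR_1}$, so this measure is at least $c(\theta)V(1)$. For small $\eta$ this contradicts (5.1). ∎

Let $\tilde S_\tau,\tilde S_\tau^*$ be the new sections at the base point $0$. Take $\theta$ small and $\sqrt\theta\le\tau\le R_1$. By Lemma 5.1 and (3.1),
$$\tilde T(S_\tau)\subset S^*_{C\tau},\qquad \tilde T^{-1}(S^*_\tau)\subset S_{C\tau},\qquad v(\tilde T0)<\theta.\tag{5.2}$$
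Hence $\tilde\Delta(x,0)=x\cdot(\tilde Tx-\tilde T0)\le C\tau$ on $S_\tau$.

Conversely, suppose $u(x)=\tau$. Then $x\cdot\tilde Tx\ge\tau-\theta$. For a small universal $\varepsilon$, (3.3) gives
$$x\cdot\tilde T0\le\frac{u(\varepsilon x)+\theta}{\varepsilon}\le\varepsilon^\sigma\tau+\frac\theta\varepsilon\le\frac\tau4.$$
So $\tilde\Delta(x,0)\ge\tau/2$. It follows that
$$\tilde S_{c\tau}\subset S_\tau\subset\tilde S_{C\tau}.$$
By (5.2) and (3.2) for the new system, the dual sections satisfy the same inclusions for $C\sqrt\theta\le\tau\le R_1$.

Now choose $\theta\ll\lambda^2$. Then $\tilde\Phi\approx\Phi$ at the heights $1$ and $\lambda$, with constants independent of $\lambda$. Also, if $R_1/R_0$ is large, $\tilde S_{2R_0}$ lies in $S_{R_1/2}$ and its image under $\tilde T$ lies in $S^*_{R_1/2}$.

Finally, exhaust $X,Y$ by smooth uniformly convex domains $X_k\Subset X$ and $Y_k\Subset Y$. On them, mollify $d_X,d_Y,\tilde a,\tilde b$ at a sufficiently small scale, and multiply by constants to match the masses. The mollified distances are positive and concave. The mollified coefficients remain constant on $S_{R_1/2}$ and $S^*_{R_1/2}$.

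The corresponding potentials are uniformly Lipschitz. By uniqueness in Brenier's theorem, they converge uniformly to $\tilde u,\tilde v$ up to additive constants. Take base points in $X_k$ converging to $0$. For large $k$, Proposition 4.1 applies to the $k$-th problem, and $\Phi_k\approx\tilde\Phi$ at the heights $1$ and $\lambda$. This proves Theorem 2.1. ∎

## 6. Proof of Theorem 2.2

We first treat an exactly flat direction. Estimates of this type appear in [JS, CT, LLMZ]. The proof below needs no boundary regularity. It adapts the measure estimates of [CG, S4].

**Lemma 6.1.** *Consider a system whose densities $f,g$ are log-concave. Suppose that $X$ and $f$ are invariant under translations along $e$. Then $|e|_\lambda\le C\lambda^{1/2}|e|_1$ for $0<\lambda\le1$.*

*Proof.* By Lemma 3.1, $u$ is a strictly convex Alexandrov solution in $X$, and $T$ is locally Hölder continuous. The densities are locally Lipschitz in the interior, so $u\in C^2(X)$ by [C1]. For $\tau>0$ put
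$$w(x)=\tfrac12\big(u(x+\tau e)+u(x-\tau e)\big),\qquad \psi=w-u\ge0.$$
At each $x\in\overline X$, the function $w$ has the subgradient $P(x)=\frac12(T(x+\tau e)+T(x-\tau e))\in\overline Y$. Log-concavity of $g$ and of the determinant gives
$$g(\nabla w)\det D^2w\ge f\quad\text{in }X.$$

*A measure estimate.* We claim that if $0<\psi(z)$ and $\psi\le M:=\frac32\psi(z)$ on $S_{C_2h}(z)$, with $C_2$ large and universal, then
$$\mu\big(S_{C_2h}(z)\cap\{\psi\ge\psi(z)/2\}\big)\ge c\,\mu(S_h(z)).\tag{6.1}$$
Let $\xi=2h/\psi(z)$. For $y\in S_h^*(z)\cap Y$, minimize $G(\cdot,y)+\xi(M-\psi)$ over the closure of $S_{C_2h}(z)$. The value at $z$ is less than $2h$. So at a minimum point $\bar x$ we have $G(\bar x,y)<2h$ and $\psi(\bar x)\ge\psi(z)/2$.

By (3.1), $\bar x\in S_{C_2h}(z)$. Thus $\bar x$ is a local minimum in $\overline X$ of $(1+\xi)u-\xi w-x\cdot y$. Replacing $w$ by its supporting plane with slope $P(\bar x)$, we find
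$$T\bar x=\frac{y+\xi P(\bar x)}{1+\xi}\in Y.$$
In particular, $\bar x$ is an interior point. The map $\Psi=(1+\xi)\nabla u-\xi\nabla w$ then satisfies $\Psi(\bar x)=y$ and $D\Psi(\bar x)\ge0$. By log-concavity, at $\bar x$,
$$f=g(\nabla u)\det D^2u\ge\big(g(\Psi)\det D\Psi\big)^{\frac1{1+\xi}}f^{\frac\xi{1+\xi}}.$$
So $g(\Psi)\det D\Psi\le f$ at all these minimum points. The area formula and (3.2) give (6.1).

*A supremum bound.* Let $\mathfrak B_r(z)$ denote the balls of the metric $\varrho$, and fix a universal $r_0$ with $S_1\subset\mathfrak B_{r_0/2}(0)$. By (3.1) and (H3), there is a universal $k$ such that
$$\mu(\mathfrak B_r(z))\ge c\,r^k\mu(S_1)\qquad\text{for }z\in\mathfrak B_{r_0}(0),\ r\le r_0.$$
Choose $z$ maximizing $(r_0-\varrho(0,z))_+^k\psi(z)$, and let $r=c\,(r_0-\varrho(0,z))$ with $c$ small. Then $\psi\le\frac32\psi(z)$ on $\mathfrak B_r(z)$. By (6.1),
$$\sup_{S_1}\psi\le Cr^k\psi(z)\le\frac{C}{\mu(S_1)}\int_{S_H}\psi\,d\mu,$$
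where $H$ is universal and $\mathfrak B_{r_0}(0)\subset S_H$.

Let $\zeta=(1-u/2H)_+$, and let $D_\tau$ be the difference quotient in the direction $e$. Since $\mu$ is invariant along $e$, for small $\tau$ we have
$$\frac2{\tau^2}\int\psi\zeta\,d\mu=-\int D_\tau u\,D_\tau\zeta\,d\mu\le C\int_{S_{3H}}(D_\tau u)^2\,d\mu\le C|e|_1^2\,\mu(S_1).$$
Letting $\tau\to0$, we get $u_{ee}\le C|e|_1^2$ in $S_1\cap X$. Follow the line through $x$ parallel to $e$ in the direction in which $u$ decreases. Since $u\ge0$, we obtain
$$(e\cdot Tx)^2\le C|e|_1^2\,u(x)\qquad\text{in }S_1.$$
The lemma follows from (3.2). ∎

For the compactness argument we use Borell's theorem [Bo]. A locally finite measure is $\frac1N$-concave if its $\frac1N$-th power satisfies the Brunn–Minkowski inequality. If its support has affine dimension $k<N$, this holds exactly when its density on the affine hull is the $(N-k)$-th power of a concave function on a convex set. The property is preserved by weak limits and by locally finite linear projections, and it implies (H3).

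**Proof of Theorem 2.2.** Suppose the theorem fails for some $\lambda$. Then there are base points, heights $h_j\to0$ and $j$-flat vectors $e_j$ such that
$$|e_j|_{\lambda h_j}>C_0\lambda^{1/2}|e_j|_{h_j}.$$
Move the base point to the origin, scale the height to $1$, and divide the measures by $V(h_j)$. Make a linear change of variables preserving $x\cdot y$, so that $S_1^*$ contains a unit ball and lies in $B_C$. By (3.2), $S_1\subset B_C$. Normalize $|e_j|_1=1$, so that $|e_j|\approx1$.

By convexity and Lemma 3.2(a), the potentials $u_j,v_j$ are uniformly coercive and locally uniformly bounded on their domains. By (3.2), they are locally uniformly Lipschitz. Along a subsequence, the closed domains converge locally in the Hausdorff sense to convex sets $\mathcal X,\mathcal Y$. The potentials, measures and transport plans also converge, and $e_j\to e\ne0$.

The limit satisfies (H1) and (H2), and (H3) shows that $\mu,\nu$ have supports $\mathcal X,\mathcal Y$. On bounded sets, the oscillations of $a$ and $b$ tend to zero by Lemma 3.2(c). Hence $\mu,\nu$ are $\frac1N$-concave. By flatness, $\mathcal X$ contains a line parallel to $e$.

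The set $\mathcal Y$ has interior points, but $\mathcal X$ may have none. Let $E\ni e$ be the span of $\mathcal X$, and let $\Pi$ be the orthogonal projection onto $E$. By (H2),
$$v(y)=\max_{x\in\mathcal X}\big(x\cdot y-u(x)\big),$$
so $v$ depends only on $\Pi y$. By the dual form of Lemma 3.2(a), $v$ is bounded wherever $\Pi y$ is bounded. Thus $\Pi$ is proper on $\mathcal Y$.

Replacing $\mathcal Y,\nu$ by their projections, we obtain a system in $E$, and the quantities $|e|_h$ are unchanged. By Borell's theorem its densities are positive powers of concave functions. A nonnegative concave function is constant along any line in its domain, so the source density is invariant along $e$. Lemma 6.1 now gives
$$\limsup_j|e_j|_\lambda\le|e|_{2\lambda}\le C\lambda^{1/2}|e|_1\le C\lambda^{1/2},$$
with $C$ universal. This is a contradiction if $C_0>C$. ∎

## 7. Proof of Theorem 1.2

Constants in this section may depend on the data, on $p$ and on $\varepsilon$. Let $\gamma_0=\min\{1,\gamma\}$, and recall that $m(h)=\operatorname{diam}S_h^*$. We first show that for $x_0\in X$, $\varepsilon>0$ and bounded $h$,
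$$m(h)^2/h\le C\,h^{-\varepsilon}\,d_X(x_0)^{\gamma_0-1}.\tag{7.1}$$

For $\gamma\ge1$ this is (3.6). Let $\gamma<1$ and take $h_k=\lambda^kh_0$, with $\lambda$ so small that $C_0^2\le\lambda^{-\varepsilon}$. Given a unit vector $e$ and an index $k$, let $j\le k$ be the last index at which $e$ is not $R$-flat. Set $j=0$ if there is none. By Theorem 2.2,
$$\frac{|e|_{h_k}^2}{h_k}\le C\Big(\frac{h_j}{h_k}\Big)^{\varepsilon}\frac{|e|^2_{h_j}}{h_j}.$$
The last factor is bounded if $j=0$. Otherwise, (3.7) and (3.6), with $s$ close to $\frac{1-\gamma}{1+\gamma}$, give
$$\frac{|e|_{h_j}^2}{h_j}=\Big(\frac{|e|_{h_j}}{h_j}\Big)^{1-\gamma}\frac{|e|_{h_j}^{1+\gamma}}{h_j^{\gamma}}\le C\,\delta_X(h_j)^{\gamma-1}h_j^{-\varepsilon}.$$
Since $\delta_X(h_j)\ge d_X(x_0)$, this proves (7.1).

We finish with a covering argument as in [S3, SY, CT]. For $x_0\in X$, let $\bar h$ be the largest height with $S_{\bar h}(x_0)\subset X$. By Lemma 3.2(c), $\bar h\ge c\,d_X(x_0)^{C}$.

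Normalize $x_0=0$ and let $z\in S_{\theta\bar h}$ with $\theta$ small. By (3.3) and (3.2), $|z|_{\bar h}\le C\theta^\sigma\bar h$. On $S_{\bar h}$ we have $u(x)\le x\cdot Tx\le C|x|_{\bar h}$. Hence the segment with endpoints $\pm c\theta^{-\sigma}z$ cannot leave $S_{\bar h}\subset X$. By concavity,
$$|d_X(z)/d_X(0)-1|\le C\theta^\sigma.$$
The same argument applies to $d_Y$ on $T(S_{\theta\bar h})$, since $S^*_{c\bar h}\subset Y$. The functions $a,b$ are uniformly continuous. So for $\theta$ small, independently of $x_0$, the function $\det D^2u$ is as close as we like to a constant on $S_{\theta\bar h}$, in relative terms.

Caffarelli's interior estimate [C1] states that a normalized solution whose right hand side is sufficiently close to $1$ is bounded in $W^{2,p}$ on the section of half the height. Put $h=\theta\bar h/2$. The section $S_h$ contains a ball of radius $ch/m(h)$. Scaling back and using (7.1), we find, for every $\varepsilon>0$,
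$$\frac1{|S_h|}\int_{S_h}|D^2u|^p\,dx\le C\Big(\frac{m(h)^2}{h}\Big)^p\le C\,d_X(x_0)^{(\gamma_0-1-\varepsilon)p}.$$

By the Vitali lemma in the metric $\varrho$, we can cover $X$ by such sections $S_{h_i}(x_i)$ so that the sections $S_{ch_i}(x_i)$ are disjoint. The two sections at $x_i$ have comparable volumes, and $d_X\approx d_X(x_i)$ on them. Therefore
$$\int_X|D^2u|^p\,dx\le C\int_Xd_X^{(\gamma_0-1-\varepsilon)p}\,dx.$$
If $(1-\gamma_0)p<1$, the right side is finite for small $\varepsilon$. ∎
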